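\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bR}{\mathbf R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\can}{\xrightarrow{\mathrm{can}}}
\newcommand{\wcan}{\xrightarrow{\mathrm{wcan}}}

\begin{document}

\title[A sharp canonical Ramsey theorem]{A sharp canonical Ramsey theorem for cliques\\ in random graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

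\begin{abstract}
By the canonical Ramsey theorem of Erd\H os and Rado, a large complete $k$-uniform hypergraph whose edges are coloured with any number of colours contains a canonically coloured clique of any prescribed order. We prove that this theorem has a \emph{sharp} threshold in the binomial random $k$-uniform hypergraph, for every $k\ge2$ and every sufficiently large clique. For graphs this covers $K_t$ for all $t\ge16$, and the same holds for almost every fixed graph $H$. These results follow from a general criterion for sharpness, which concerns arbitrary families of forbidden colour patterns and places no bound on the number of colours.
\end{abstract}

\maketitle

\section{Introduction}

Ramsey's theorem finds a monochromatic clique in a large complete graph as long as the number of colours is fixed in advance. With an unlimited palette monochromatic cliques can be avoided, but a short list of very regular colourings cannot. This paper is about how abruptly that phenomenon sets in when the host is a random graph or a random $k$-uniform hypergraph ($k$-graph) of growing density.

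\begin{definition}[Canonical colourings]
Let $H$ be a $k$-graph, $\sigma$ an ordering of $V(H)$ and $I\subseteq[k]$. For an edge $e=\{v_1<_\sigma\dots<_\sigma v_k\}$ put $e_I=\{v_i:i\in I\}$. A colouring $\chi\colon E(H)\to\NN$ is \emph{$I$-canonical with respect to $\sigma$} if $\chi(e)=\chi(e')$ holds exactly when $e_I=e'_I$. It is \emph{canonical} if this is so for some $I$ and some $\sigma$.
\end{definition}

The cases $I=\emptyset$ and $I=[k]$ are the \emph{monochromatic} and \emph{rainbow} colourings. For graphs, the case $I=\{1\}$ is the \emph{lexicographic} colouring. We use the following properties, which for graphs are those of Alvarado, Kohayakawa, Morris and Mota~\cite{AKMM}.

\begin{definition}[Canonical Ramsey properties]
We write $G\can K_t^{(k)}$ if every edge colouring of the $k$-graph $G$ contains a canonical copy of the clique $K_t^{(k)}$. For graphs $G$ and $H$, we write $G\wcan H$ if every edge colouring of $G$ contains a canonical copy of $H$. We write $G\can H$ if, for every edge colouring of $G$ and every ordering $\sigma$ of $V(H)$, some copy of $H$ is monochromatic, rainbow, or lexicographic with respect to $\sigma$.
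\end{definition}

The three notions agree for complete graphs.

\begin{theorem}[Erd\H os--Rado~\cite{ER}]\label{thm:ER}
For all $t\ge k\ge 2$ and all sufficiently large $n$, we have $K_n^{(k)}\can K_t^{(k)}$.
\end{theorem}

\subsection{Ramsey properties of random graphs}
Let $\bG^{(k)}(n,p)$ be the binomial random $k$-graph. For an increasing property, let $p_c=p_c(n)$ be the density at which it has probability $1/2$. The threshold is \emph{sharp} if, for each fixed $\eps>0$, the probability tends to $0$ at $(1-\eps)p_c$ and to $1$ at $(1+\eps)p_c$. Define
\[
m_k(H)=\max\Big\{\frac{e(J)-1}{v(J)-k}: J\subseteq H,\ e(J)\ge2\Big\},
\]
and call $H$ \emph{strictly balanced} if only $J=H$ attains the maximum.

R\"odl and Ruci\'nski~\cite{RR93,RR95} showed that, if the graph $H$ contains a cycle and $r\ge2$ is fixed, then the property that every $r$-colouring contains a monochromatic $H$ has $p_c=\Theta(n^{-1/m_2(H)})$. Sharpness took much longer. Starting from Friedgut's criterion~\cite{F}, Friedgut, R\"odl, Ruci\'nski and Tetali~\cite{FRRT} proved it for triangles in two colours, and Schacht and Schulenburg~\cite{SS} for strictly balanced nearly bipartite graphs in two colours. Friedgut, Kuperwasser, Samotij and Schacht~\cite{FKSS} then handled any fixed number of colours, for a class of graphs that includes all cliques and cycles.

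With an unlimited palette, the work so far has concerned the order of magnitude of $p_c$. Kam\v cev and Schacht~\cite{KS} proved that it is $n^{-1/m_2(K_t)}$ for $K_t$ with $t\ge4$. Alvarado, Kohayakawa, Morris and Mota~\cite{AKMM} determined it for even cycles up to a factor $\log n$.

\subsection{Sharp thresholds for the canonical Ramsey property}
Our main result shows that the Erd\H os--Rado theorem has a sharp threshold in every uniformity.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is $t_0(k)$, with $t_0(2)=16$, such that the following holds for $H=K_t^{(k)}$ whenever $t\ge t_0(k)$. There is a function $c(n)$, bounded between two positive constants, such that for every $\eps>0$
\[
\lim_{n\to\infty}\PP\big[\bG^{(k)}(n,p)\can H\big]=
\begin{cases}
0&\text{if }p\le(1-\eps)\,c(n)\,n^{-1/m_k(H)},\\
1&\text{if }p\ge(1+\eps)\,c(n)\,n^{-1/m_k(H)}.
\end{cases}
\]
\end{theorem}

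A statement holds for \emph{almost every} graph if the proportion of graphs on $[t]$ that satisfy it tends to $1$ as $t\to\infty$.

\begin{theorem}\label{thm:almost}
For almost every graph $H$, both $\bG^{(2)}(n,p)\can H$ and $\bG^{(2)}(n,p)\wcan H$ have sharp thresholds of order $n^{-1/m_2(H)}$.
\end{theorem}

Both theorems come from one criterion. A \emph{pattern} on $H$ is a partition of $E(H)$. Given a family $\cP$ of patterns, a colouring of $G$ is \emph{$\cP$-free} if the colour classes induce no member of $\cP$ under any embedding of $H$ into $G$. We write $G\to\cP$ if $G$ has no $\cP$-free colouring. If each $k$-set $f$ has a list $L(f)\subseteq\NN$, then a $k$-graph is \emph{$L$-colourable} if it has a $\cP$-free colouring from these lists.

\begin{definition}[Unobstructed families]\label{def:unob}
A $k$-graph $F$ is \emph{sparse} if $e(J)\le m_k(H)v(J)$ for all $J\subseteq F$. The family $\cP$ is \emph{unobstructed} if for every sparse $F$ there is $\ell\ge\max\{v(F),v(H)\}$ such that every list assignment $L$ on the edges of $K_\ell^{(k)}$ satisfies
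\begin{equation}\label{eq:unob}
\text{every copy of $H$ is $L$-colourable}\quad\Longrightarrow\quad\text{some copy of $F$ is $L$-colourable}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $H$ be a strictly balanced $k$-graph with $m_k(H)>1$, and let $\cP$ be an unobstructed family of patterns on $H$. If the property $\bG^{(k)}(n,p)\to\cP$ has $p_c=\Theta(n^{-1/m_k(H)})$, then its threshold is sharp.
\end{theorem}

\begin{remark}
We do not show that $c(n)$ converges; see~\cite{Conlon,FKSS} for this question with finitely many colours. We also do not treat the ordered variant in~\cite{KS}, where the copy must inherit its order from $[n]$, or the graphs $K_t$ with $4\le t\le15$.

For $K_4$ the criterion fails. Give every two disjoint edges a common colour that appears in no other list. Then each $K_4$ can be coloured non-canonically. But any list colouring of the sparse graph $K_6$ repeats at most seven colours, so one of its fifteen copies of $K_4$ is rainbow.
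\end{remark}

\subsection{Related works}
In~\cite{AKMMlist}, a random canonical Ramsey theorem is proved for graphs and hypergraphs whose colours come from bounded lists fixed in advance. For $k\ge3$ we know of no published bound $p_c=O(n^{-1/m_k(H)})$ without this restriction, so we prove the bound we need in Appendix~\ref{app}. That proof combines the container argument of~\cite{AKMMlist,NS} with the distinction between frequent and rare colours used in~\cite{AKMM,KS,LR}. Canonical Ramsey thresholds in random sets of integers are studied in~\cite{AKMMO,LWWY}.

\subsection{Proof components}
As in~\cite{FKSS,FRRT,SS}, we assume that the threshold is coarse and compare the effect of adding one small \emph{booster} with that of adding many random edges. The use of list colourings in this comparison is due to~\cite{FKSS}. Those proofs rely on a fixed palette, whereas here the random $k$-graph $G$ has $\exp(\Theta(e(G)\log n))$ essentially different colourings. The same count causes the logarithmic factor in~\cite{AKMM}.

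Our proof has three main ingredients.
\begin{itemize}
\item Harris's inequality turns one booster into many vertex sets on which \emph{every} placement of the booster is effective. This lets us apply Ramsey's theorem to lists.
\item We replace a colouring by a \emph{sketch}, which has only $O(e(G))$ bits but still records the colours available to a new edge.
\item We condition on a small part of the sketch to make the lists of different new edges nearly independent. This is a form of the pinning method~\cite{M,RT}, which Kozma and Samotij~\cite{KoSa} used as an alternative to hypergraph containers.
\end{itemize}

\subsubsection*{Organisation}
Section~\ref{sec:prelim} contains notation and tools. In Section~\ref{sec:overview} we derive our theorems from four lemmas. These are proved in Sections~\ref{sec:fatal}, \ref{sec:lists} and~\ref{sec:sparse} and in Appendix~\ref{app}.

\section{Preliminaries}\label{sec:prelim}

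\subsection{Notation}
Throughout, $H$ is a strictly balanced $k$-graph with $t$ vertices, $h$ edges and $m:=m_k(H)>1$. In particular $h\ge3$. We write $\bG(n,p)$ for $\bG^{(k)}(n,p)$ and $K_W$ for the complete $k$-graph on $W$. An event holds a.a.s.\ if its probability tends to $1$. For the inequalities of Chernoff, Harris and Janson see~\cite{JLR}.

Define the \emph{weight} of a $k$-graph $J$ by $w(J)=v(J)-e(J)/m$, and put
\[
w_0=k-1/m,\qquad \tau=n^{-1/m},\qquad N=n^{w_0}=\tau n^k=\tau^hn^t .
\]
If $p=\Theta(\tau)$, the expected number of copies of $J$ in $\bG(n,p)$ is $\Theta(n^{w(J)})$. We have $w(J\cup J')=w(J)+w(J')-w(J\cap J')$. Both $H$ and a single edge have weight $w_0$. By strict balance there is $0<\eta\le\min\{1/m,1-1/m\}$ such that
\begin{equation}\label{eq:bal}
w(J)\ge w_0+\eta\quad\text{for every other $J\subseteq H$ with at least one edge.}
\end{equation}
Since $m>1$, deleting a vertex of degree at most one would decrease the weight. Hence $H$ has minimum degree at least two.

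\subsection{Random hypergraph properties}
Let $G$ be a $k$-graph on $[n]$. A \emph{completion} of a $k$-set $f$ is a copy of $H$ in $G\cup\{f\}$ that contains $f$. Let $\partial f$ be the set of edges other than $f$ that lie in completions of $f$. For $W\subseteq[n]$, let $\partial W$ be the union of the sets $\partial f$ with $f\subseteq W$.

\begin{definition}[Clean sets]
The set $W$ is \emph{$b$-clean} if
\begin{enumerate}[(a)]
\item no edge of $G$ lies in $W$;
\item every copy of $H$ in $G\cup K_W$ with an edge $f\subseteq W$ either lies in $W$ or meets $W$ only in $f$;
\item the completions of the $k$-subsets of $W$ are pairwise vertex-disjoint outside $W$;
\item $|\partial W|\le b$.
\end{enumerate}
\end{definition}

For such $W$ the sets $\partial f$ with $f\subseteq W$ are pairwise disjoint. Given $\ell$ and $b$, let $\pi(e,e')$ be the proportion of all $\ell$-sets $W$ that are $b$-clean and satisfy $e,e'\in\partial W$. Put $\pi(e)=\pi(e,e)$.

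\begin{lemma}\label{lem:random}
Let $p=\Theta(\tau)$, $\ell\ge t$ and $\beta>0$. There is $b$ such that, for large $n$, the following hold in $\bG\sim\bG(n,p)$ with probability at least $1-\beta/3$.
\begin{enumerate}[(1)]
\item There are at most $bN$ edges and at most $bN$ copies of $H$.
\item Every $k$-set has at most $n^{o(1)}$ completions.
\item All but a proportion $\beta/4$ of the $\ell$-sets are $b$-clean.
\item $\sum_{e\ne e'}\pi(e,e')^2\le n^{-\eta/2}/N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Markov's inequality. For the other parts, note that the expected number of ways to extend a given copy of $J\subseteq H$ to a copy of $H$, using edges of $\bG$, is $O(n^{w_0-w(J)})$.

For (2), choose several completions of a fixed $f$ one after another. Each meets the union of $f$ and the earlier ones in a $k$-graph containing $f$, so each contributes a factor $O(1)$. Thus every moment of the number of completions is bounded. Markov's inequality and a union bound give (2).

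For (3), fix $W$. A.a.s.\ (a) holds, and so does (b) by~\eqref{eq:bal}. The expected number of completions is $O(1)$, so (d) fails with probability $O(1/b)$. Now consider distinct completions $Q$ of $f$ and $Q'$ of $f'$ that meet $W$ only in $f$ and $f'$ respectively and share a vertex outside $W$. Then $J=Q'\cap(Q\cup K_W)$ has an edge and more than $k$ vertices. Moreover $J\ne Q'$. Otherwise $E(Q)\setminus\{f\}=E(Q')\setminus\{f'\}$, and the minimum degree condition forces $f=f'$ and $Q=Q'$. By~\eqref{eq:bal} the expected number of such pairs is $o(1)$. So $W$ fails to be clean with probability $O(1/b)+o(1)$, and Markov's inequality gives (3).

For (4), define a \emph{link on $W$} as follows. Take one or two copies of $H$, each meeting $W$ exactly in one of its edges and vertex-disjoint outside $W$. Delete the edges inside $W$ and add all vertices of $W$. Every link has weight $\ell$. If $W$ is clean, any two edges of $\partial W$ lie in a link on $W$ contained in $\bG$. So the sum in (4) is at most $O(n^{-2\ell})$ times the number of pairs of links in $\bG$ with at least two common edges. The expected number of pairs with intersection isomorphic to $J$ is $O(n^{2\ell-w(J)})$.

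By Markov's inequality it now suffices to show that $w(J)\ge w_0+\eta$ whenever $J$ lies in a link and has at least two edges. We may assume that $J$ has no isolated vertices. If $J$ lies in one of the copies of $H$, this is~\eqref{eq:bal}. Otherwise $J$ is the edge-disjoint union of non-empty parts $J_1,J_2$ in the two copies. If they share fewer than $k$ vertices, then $w(J)\ge2w_0-(k-1)=w_0+1-1/m$. If they share $k$ vertices, these form the deleted edge of both copies. Restoring that edge shows that $w(J_i)\ge w_0+1/m=k$, and so $w(J)\ge k=w_0+1/m$.
\end{proof}

\begin{lemma}\label{lem:disjoint}
Let $q=\Theta(\tau)$ and $\bR\sim\bG(n,q)$. For a family $A$ of copies of $H$ on $[n]$, let $\nu(A)$ be the largest number of edge-disjoint members of $A$ contained in $\bR$. For every $\kappa>0$ there is $c>0$ such that, for large $n$,
\begin{enumerate}[(1)]
\item $\PP[\nu(A)\le cN]\le e^{-cN}$ whenever $|A|\ge\kappa n^t$;
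\item $\PP[\nu(A)\ge cN]\le\big(e|A|q^h/(cN)\big)^{cN}$ for every $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is a union bound over families of edge-disjoint copies. For (1), let $\bR'$ keep each edge of $\bR$ with probability $1/2$. In $\bR'$ the expected number of members of $A$ is $\Omega(N)$, and the expected number of pairs of copies sharing an edge is $O(N)$. By Janson's inequality, $\bR'$ contains no member of $A$ with probability at most $e^{-c'N}$ for some $c'>0$. If $\nu(A)\le cN$, then some set of at most $hcN$ edges meets all members of $A$ in $\bR$. Hence $2^{-hcN}\PP[\nu(A)\le cN]\le e^{-c'N}$, and we take $c=c'/(h+1)$.
\end{proof}

\subsection{Boosters}
We use Bourgain's theorem~\cite[Appendix]{F} in the form given in~\cite[Section~10.5]{OD}. For a finite set $X$, let $X_p$ be its $p$-random subset.

\begin{theorem}[Bourgain]\label{thm:Bourgain}
For all $\alpha,C>0$ there are $\delta,B>0$ with the following property. Let $\cA$ be an increasing family of subsets of $X$, and put $\mu(p)=\PP[X_p\in\cA]$. Suppose that $p\le\delta$, $\alpha\le\mu(p)\le1-\alpha$ and $p\mu'(p)\le C$. Call $F\subseteq X$ a \emph{booster} if $|F|\le B$ and $\PP[X_p\cup F\in\cA]\ge\mu(p)+\delta$. Then $X_p$ contains a booster with probability at least $\delta$.
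\end{theorem}

The statement in~\cite{OD} fixes a numerical lower bound on the variance, which may be replaced by any positive constant. It also allows boosters that lower the probability. These do not exist when $\cA$ is increasing and $p$ is small.

\section{Proof overview}\label{sec:overview}

The proof of Theorem~\ref{thm:criterion} plays two lemmas against each other. Both concern the following sets.

\begin{definition}[Fatal sets]
Fix $\cP$ and a $k$-graph $F$. A vertex set $W$ is \emph{fatal} for $G$ if $G\cup F'\to\cP$ for every copy $F'$ of $F$ in $K_W$. For independent $\bG\sim\bG(n,p)$ and $\bR\sim\bG(n,q)$, let $\mathcal E(\ell,\beta)$ be the event that $\bG\cup\bR$ has a $\cP$-free colouring and at least a proportion $\beta$ of the $\ell$-sets are fatal for $\bG$.
\end{definition}

The first lemma says that a coarse threshold makes this event occur with positive probability.

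\begin{lemma}[Many fatal sets]\label{lem:fatal}
Suppose that $\bG(n,p)\to\cP$ has $p_c=\Theta(\tau)$ and that its threshold is not sharp. Then there is a sparse $F$ with the following property. For every $\ell\ge v(F)$ there are $\beta>0$ and $p,q=\Theta(\tau)$ such that $\PP[\mathcal E(\ell,\beta)]\ge\beta$ for infinitely many $n$.
\end{lemma}

The second lemma is the heart of the paper. Since colourings of $\bG$ survive the addition of $\bR$, the lists of colours available to new edges must allow almost every copy of $H$ to be coloured. If these lists behave independently, then~\eqref{eq:unob} produces a harmless copy of $F$ in almost every $\ell$-set.

\begin{lemma}[Few fatal sets]\label{lem:key}
Suppose that $F$ and $\ell\ge\max\{v(F),t\}$ satisfy~\eqref{eq:unob} for every list assignment. Let $p,q=\Theta(\tau)$ and $\beta>0$. Then $\PP[\mathcal E(\ell,\beta)]<\beta$ for all large $n$.
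\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
If the threshold is not sharp, take $F$ from Lemma~\ref{lem:fatal} and then $\ell$ from Definition~\ref{def:unob}. The conclusions of Lemmas~\ref{lem:fatal} and~\ref{lem:key} contradict each other.
\end{proof}

Call $\cP$ a \emph{canonical family} if all its patterns are canonical and no canonical colouring of $K_t^{(k)}$ is $\cP$-free. The family of all canonical patterns is an example. For a graph $H$ with an ordering $\sigma$, another example is the family $\cP_\sigma$ of the monochromatic, rainbow and $\sigma$-lexicographic patterns. Indeed, a $\{2\}$-canonical clique is lexicographic in the reverse order. The next two lemmas supply the hypotheses of Theorem~\ref{thm:criterion} for canonical families.

\begin{lemma}\label{lem:unob}
For a suitable $t_0(k)$ with $t_0(2)=16$, the following holds for $H=K_t^{(k)}$ with $t\ge t_0(k)$, and also for almost every graph $H$. The $k$-graph $H$ is strictly balanced, has $m>1$ and contains $K_{k+2}^{(k)}$, and every canonical family on $H$ is unobstructed.
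\end{lemma}

\begin{lemma}\label{lem:order}
For every canonical family $\cP$ on $H$, the property $\bG(n,p)\to\cP$ has $p_c=O(\tau)$.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:almost}]
Let $H$ be as in Lemma~\ref{lem:unob} and let $\cP$ be a canonical family. For some $c>0$, a.a.s.\ $\bG(n,c\tau)$ has a $2$-colouring with no monochromatic $H$. This is proved in~\cite{RR93} for graphs and in~\cite{NPSS} for hypergraph cliques. Such a colouring is $\cP$-free, because an $I$-canonical colouring of $K_{k+2}^{(k)}$ with $I\ne\emptyset$ uses at least three colours. With Lemma~\ref{lem:order} this gives $p_c=\Theta(\tau)$, so the threshold is sharp by Theorem~\ref{thm:criterion}.

Taking the family of all canonical patterns proves Theorem~\ref{thm:main} and the statement about $\wcan$. Finally, $G\can H$ holds if and only if $G\to\cP_\sigma$ for each of the finitely many $\sigma$. The largest of their sharp thresholds is a sharp threshold for this property.
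\end{proof}

\section{Fatal sets at a coarse threshold}\label{sec:fatal}

\begin{proof}[Proof of Lemma~\ref{lem:fatal}]
Let $\cA$ be the family of $k$-graphs $G$ on $[n]$ with $G\to\cP$, and let $\mu(p)$ be its probability. Since the threshold is not sharp, there are $\alpha,\eps>0$ and infinitely many $n$ for which $\alpha\le\mu\le1-\alpha$ on an interval $[p_0,e^\eps p_0]$ with $p_0=\Theta(\tau)$.

Choose $x\in[0,\eps]$ maximising $\mu(e^xp_0)-2x/\eps$, and put $p=e^xp_0$. Comparison with $x=0$ shows that $x\le\eps/2$. Hence
\begin{equation}\label{eq:flat}
\mu(e^yp)-\mu(p)\le2y/\eps\quad\text{for all }0\le y\le\eps/2,
\end{equation}
and in particular $p\mu'(p)\le2/\eps$. Let $\bG\sim\bG(n,p)$. Apply Theorem~\ref{thm:Bourgain} and pass to a subsequence. We obtain $\delta>0$ and a fixed $k$-graph $F$ that appears in $\bG$ with probability bounded away from zero and satisfies
\[
\PP[\bG\cup F'\in\cA]\ge\mu(p)+\delta
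\]
for one, and so by symmetry for every, copy $F'$ of $F$. Since $F$ appears with probability bounded away from zero, none of its subhypergraphs has negative weight. Thus $F$ is sparse.

Fix an $\ell$-set $W$, and let $\bG_0$ consist of the edges of $\bG$ disjoint from $W$. For a copy $F'$ of $F$ in $K_W$, put
\[
u=\PP[\bG\in\cA\mid\bG_0]\qquad\text{and}\qquad u'=\PP[\bG\cup F'\in\cA\mid\bG_0].
\]
Permutations of $W$ fix $\bG_0$, so $u'$ does not depend on $F'$. Given $\bG_0$, the events $\bG\cup F'\in\cA$ are increasing in the remaining edges. If $K_W$ contains $M$ copies of $F$, then Harris's inequality gives
\[
\PP[W\text{ is fatal}\mid\bG_0]\ge(u')^M .
\]

We must also ensure that $\bG\notin\cA$. By Russo's formula and symmetry, each $k$-set is pivotal for $\cA$ with probability $\mu'(p)/\binom nk$. The Efron--Stein inequality, applied to the $k$-sets that meet $W$, therefore gives
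\[
\EE[u(1-u)]\le p\cdot\ell\binom{n-1}{k-1}\cdot\mu'(p)\binom nk^{-1}=O(1/n).
\]
As $\EE[u'-u]\ge\delta$, the event $D=\{u'-u\ge\delta/2\}$ has probability at least $\delta/2$. On $D$ we have $1-u\ge\delta/2$, so $\EE[u\mathbf 1_D]=o(1)$. Thus
\[
\PP[W\text{ is fatal and }\bG\notin\cA]\ge\EE\big[((u')^M-u)\mathbf 1_D\big]\ge(\delta/2)^{M+1}-o(1)\ge3\beta,
\]
where $\beta=(\delta/2)^{M+1}/4$.

Averaging over $W$, with probability at least $2\beta$ we have $\bG\notin\cA$ and at least a proportion $\beta$ of the $\ell$-sets are fatal. Put $q=\beta\eps p/2$. By~\eqref{eq:flat}, the probability that $\bG\notin\cA$ and $\bG\cup\bR\in\cA$ is at most $\beta$. Hence $\PP[\mathcal E(\ell,\beta)]\ge\beta$.
\end{proof}

\section{Lists of available colours}\label{sec:lists}

In this section we prove Lemma~\ref{lem:key}. Suppose that $\PP[\mathcal E(\ell,\beta)]\ge\beta$ for arbitrarily large $n$. Then with probability at least $\beta/2$ the outcome $G$ of $\bG$ has the following two properties: at least a proportion $\beta$ of the $\ell$-sets are fatal for $G$, and
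\begin{equation}\label{eq:survive}
\PP[G\cup\bR\text{ has a $\cP$-free colouring}]\ge\beta/2 .
\end{equation}
Fix such a $G$ that also satisfies Lemma~\ref{lem:random}, and say \emph{clean} for $b$-clean. We will find a fatal set $W$ and a copy $F'\subseteq K_W$ of $F$ such that $G\cup F'$ has a $\cP$-free colouring, which is absurd.

\subsection{Sketches of colourings}
Two edges of $G$ are \emph{neighbours} if they lie in a common copy of $H$ in $G$. By Lemma~\ref{lem:random}(2), each edge has at most $n^{o(1)}$ neighbours.

Let $\chi\colon E(G)\to[n^k]$ be a $\cP$-free colouring. A \emph{cell} is a connected component of a colour class under the neighbour relation. A cell is \emph{small} if it has at most $\log^2n$ edges, and \emph{large} otherwise. Two distinct cells \emph{touch} if they contain a pair of neighbours. Cells that touch have different colours.

\begin{definition}[Sketch]
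The \emph{sketch} of $\chi$ consists of the partition of $E(G)$ into cells, together with the colours of the large cells.
\end{definition}

The partition is determined by the patterns on the at most $bN$ copies of $H$, and there are at most $bN/\log^2n$ large cells. So the number of sketches is at most
\begin{equation}\label{eq:sketches}
h^{hbN}\cdot n^{kbN/\log^2n}=e^{O(N)}.
\end{equation}

A sketch assigns a set $\Lambda(e)\subseteq\NN$ to each edge $e$ of $G$. If the cell of $e$ is large, let $\Lambda(e)=\{\chi(e)\}$. If it is small, let $\Lambda(e)$ consist of all colours except those of the large cells that touch it. In both cases $\chi(e)\in\Lambda(e)$. As the sketch varies, $\Lambda(e)$ takes at most $\exp(n^{o(1)})$ values.

The sketch also assigns a list $L(f)$ to each $k$-set $f$. We put $c\in L(f)$ if one can give $f$ the colour $c$, and each $e\in\partial f$ a colour from $\Lambda(e)$, so that every completion of $f$ is $\cP$-free. Note that $L(f)$ depends only on $(\Lambda(e))_{e\in\partial f}$.

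Call two distinct edges \emph{close} if their cells are both small and either coincide or touch. A set $W$ is \emph{separated} if $\partial W$ contains no close pair.

\begin{claim}\label{clm:sketch}
The following hold for every $\chi$ and its sketch.
\begin{enumerate}[(1)]
\item If $\chi$ extends to a $\cP$-free colouring of $G\cup R$, then every copy of $H$ in $R$ is $L$-colourable.
\item If $W$ is clean and separated and $F'\subseteq K_W$ is $L$-colourable, then $G\cup F'$ has a $\cP$-free colouring.
\item The proportion of $\ell$-sets that are clean but not separated is at most $n^{-\eta/4+o(1)}$.
\end{enumerate}
\end{claim}

\begin{proof}
Since $\chi(e)\in\Lambda(e)$ for all $e$, the extension gives each edge $f$ of $R$ a colour from $L(f)$. This proves (1).

For (2), take a $\cP$-free colouring of $F'$ from its lists. For each edge $f$ of $F'$, choose colours on $\partial f$ as in the definition of $L(f)$. These choices are compatible because the sets $\partial f$ are disjoint. Now colour $G$ as follows. Large cells keep their colours. A small cell that contains an edge with a chosen colour receives that colour; it contains only one such edge, as $W$ is separated. Every other small cell receives a new colour of its own.

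Cells that touch still have different colours, by the definition of $\Lambda$ and because $W$ is separated. So every copy of $H$ in $G$ has the same pattern as under $\chi$. As $W$ is clean, every other copy of $H$ in $G\cup F'$ either lies in $F'$ or is a completion of an edge of $F'$. These copies are $\cP$-free by construction.

For (3), there are at most $Nn^{o(1)}$ close pairs. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:random}(4), the sum of $\pi(e,e')$ over these pairs is at most $n^{-\eta/4+o(1)}$.
\end{proof}

\subsection{Making the lists independent}
From now on, condition $\bR$ on the event in~\eqref{eq:survive}. For each outcome, fix a $\cP$-free colouring of $G\cup\bR$ with colours in $[n^k]$, and let $\mathbf S$ be the sketch of its restriction to $G$. The sets $\Lambda(e)$ and $L(f)$ are now random variables. For $T\subseteq E(G)$ write $\Lambda(T)=(\Lambda(e))_{e\in T}$. We denote Shannon entropy by $\mathrm H$ and mutual information by $\mathrm I$.

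\begin{claim}\label{clm:pin}
There is $P\subseteq E(G)$ such that $X=\Lambda(P)$ has $e^{o(N)}$ possible values and the following holds. Let $d(W,x)$ be the total variation distance between the law of $\Lambda(\partial W)$ given $X=x$ and the product of its marginals. Then, for a uniformly random $\ell$-set $W$ independent of $X$,
\[
\EE\big[\mathbf 1[W\text{ is clean}]\,d(W,X)\big]=o(1).
\]
\end{claim}

\begin{proof}
Let $\mathbf P$ contain each edge of $G$ independently with probability $\theta=n^{-\eta/(4b)}$. Fix an edge $e$ with $\pi(e)>0$. Put $\phi(P)=\mathrm H(\Lambda(e)\mid\Lambda(P))$, so that $0\le\phi\le n^{o(1)}$. Let $\mathbf T=\partial W\setminus\{e\}$, where $W$ is uniform among the clean $\ell$-sets with $e\in\partial W$, and let $\mathbf T'$ be an independent copy of $\mathbf T$.

The law of $\mathbf P\cup\mathbf T$ has density
\[
D(P)=\EE_{\mathbf T}\big[\theta^{-|\mathbf T|}\mathbf 1[\mathbf T\subseteq P]\big]
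\]
with respect to the law of $\mathbf P$. Its variance is
\[
\EE\big[\theta^{-|\mathbf T\cap\mathbf T'|}\big]-1\le\theta^{-b}\,\PP[\mathbf T\cap\mathbf T'\ne\emptyset]\le\theta^{-b}\sum_{e'\ne e}\frac{\pi(e,e')^2}{\pi(e)^2}.
\]
Since $\EE[\phi(\mathbf P)-\phi(\mathbf P\cup\mathbf T)]=\EE[\phi(\mathbf P)(1-D(\mathbf P))]$, it follows that
\[
\pi(e)\,\EE\big[\phi(\mathbf P)-\phi(\mathbf P\cup\mathbf T)\big]\le n^{o(1)}\theta^{-b/2}\Big(\sum_{e'\ne e}\pi(e,e')^2\Big)^{1/2}.
\]
Also $\phi(P)-\phi(P\cup T)=\mathrm I(\Lambda(e);\Lambda(T)\mid\Lambda(P))$. Define
\[
\Phi(P)=\EE_W\Big[\mathbf 1[W\text{ is clean}]\sum_{e\in\partial W}\mathrm I\big(\Lambda(e);\Lambda(\partial W\setminus\{e\})\mid\Lambda(P)\big)\Big].
\]
Summing over $e$, and using the Cauchy--Schwarz inequality with parts (1) and (4) of Lemma~\ref{lem:random}, we get
\[
\EE\,\Phi(\mathbf P)\le n^{o(1)}\theta^{-b/2}n^{-\eta/4}=n^{-\eta/8+o(1)}.
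\]

By Markov's inequality some $P$ has $\Phi(P)=o(1)$ and $|P|\le3\theta bN$. Then $X$ has at most $\exp(|P|n^{o(1)})=e^{o(N)}$ possible values. By the chain rule, the inner sum in $\Phi(P)$ is at least the average, over $X$, of the relative entropy of the conditional law of $\Lambda(\partial W)$ with respect to the product of its marginals. The inequalities of Pinsker and Jensen finish the proof.
\end{proof}

\subsection{Most copies of $H$ are colourable}
For $\zeta>0$ and a value $x$ of $X$, let $A_x$ be the family of copies $Q$ of $H$ on $[n]$ with
\[
\PP[Q\text{ is $L$-colourable}\mid X=x]<\zeta .
\]

\begin{claim}\label{clm:flex}
For every $\kappa>0$ there is $\zeta>0$, independent of $n$, such that $\PP[|A_X|\ge\kappa n^t]=o(1)$.
\end{claim}

\begin{proof}
Each value $S$ of $\mathbf S$ determines a value $x$ of $X$. Let $B_S$ consist of the members of $A_x$ that are colourable from the lists of $S$. For fixed $x$ and $S$, the families $A_x$ and $B_S$ are deterministic.

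Take $c$ from Lemma~\ref{lem:disjoint}. If $\zeta$ is small enough, the following two statements hold a.a.s.\ for the unconditioned $\bR$.
\begin{enumerate}[(i)]
\item $\nu(A_x)>cN$ for every $x$ with $|A_x|\ge\kappa n^t$.
\item $\nu(B_S)<cN$ for every $S$ with $|B_S|\le2\zeta n^t$.
\end{enumerate}
Indeed, in (i) there are $e^{o(N)}$ values $x$, each failing with probability at most $e^{-cN}$. In (ii) there are $e^{O(N)}$ sketches by~\eqref{eq:sketches}, each failing with probability at most $O(\zeta/c)^{cN}$. By~\eqref{eq:survive}, both statements also hold a.a.s.\ after conditioning.

Claim~\ref{clm:sketch}(1) gives $\nu(A_X)=\nu(B_{\mathbf S})$. So the event that $|A_X|\ge\kappa n^t$ and $|B_{\mathbf S}|\le2\zeta n^t$ has probability $o(1)$. On the other hand, $\EE[|B_{\mathbf S}|\mid X]\le\zeta n^t$. Hence, whatever the value of $X$, the inequality $|B_{\mathbf S}|\le2\zeta n^t$ has conditional probability at least $1/2$. The claim follows.
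\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Choose $\kappa>0$ so that, for any family of at most $\kappa n^t$ copies of $H$, at most a proportion $\beta/4$ of the $\ell$-sets contain a member of the family. Take $\zeta$ from Claim~\ref{clm:flex}.

By Claims~\ref{clm:sketch}(3), \ref{clm:pin} and~\ref{clm:flex}, we can fix a value $x$ with $|A_x|<\kappa n^t$ such that all but $o(n^\ell)$ clean $\ell$-sets $W$ satisfy
\begin{equation}\label{eq:goodW}
d(W,x)+\PP[W\text{ is not separated}\mid X=x]=o(1).
\end{equation}
At least a proportion $\beta$ of the $\ell$-sets are fatal, and at most a proportion $\beta/4$ are not clean. So there is a fatal, clean set $W$ that satisfies~\eqref{eq:goodW} and contains no member of $A_x$.

Condition on $X=x$. Let $L'$ be a random list assignment on $K_W$ whose lists are independent, with $L'(f)$ distributed as $L(f)$. The sets $\partial f$ are disjoint, so $L'$ and the restriction of $L$ to $K_W$ are at total variation distance $o(1)$. In particular, each copy of $H$ in $K_W$ is $L'$-colourable with probability at least $\zeta/2$.

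Choose a constant $g$ with $\ell^t(1-\zeta/2)^g\le1/2$. Let $L_1,\dots,L_g$ be independent copies of $L'$, and put $L^*(f)=L_1(f)\cup\dots\cup L_g(f)$. With probability at least $1/2$, every copy of $H$ in $K_W$ is $L^*$-colourable. In that case some copy of $F$ is $L^*$-colourable, by~\eqref{eq:unob}.

Now choose an index $j(f)\in[g]$ uniformly and independently for each $f$. Given a colouring of a copy of $F$ from $L^*$, the probability that every edge $f$ of the copy has its colour in $L_{j(f)}(f)$ is at least $g^{-e(F)}$. Because the lists of $L'$ are independent, the assignment $f\mapsto L_{j(f)}(f)$ has the same law as $L'$. So some copy of $F$ in $K_W$ is $L'$-colourable with probability at least $g^{-e(F)}/2$.

This bound does not depend on $n$. By~\eqref{eq:goodW}, there is therefore a sketch for which $W$ is separated and some copy $F'\subseteq K_W$ of $F$ is $L$-colourable. By Claim~\ref{clm:sketch}(2), $G\cup F'$ has a $\cP$-free colouring. This contradicts the fact that $W$ is fatal.
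\end{proof}

\section{Colouring sparse hypergraphs from lists}\label{sec:sparse}

Here we prove Lemma~\ref{lem:unob}. The restriction of a canonical colouring to a clique is canonical. So a copy of $H$ is safe as soon as it contains one non-canonical clique. We first show that the lists allow such cliques of bounded order. We then find room for them in every sparse $k$-graph.

\begin{lemma}\label{lem:small}
For every $k\ge2$ there is $s=s(k)\ge2k$, with $s(2)=4$, such that the following holds. Let $\cP$ be a canonical family on $H$, let $r\in\NN$, and let $\ell$ be sufficiently large. If every copy of $H$ in $K_\ell^{(k)}$ is $L$-colourable, then there are $r$ vertices on which every copy of $K_s^{(k)}$ has a non-canonical colouring from the lists.
\end{lemma}

\begin{proof}
All lists are non-empty, since every edge lies in a copy of $H$. Suppose the conclusion fails. By Ramsey's theorem there is a set $Z$, as large as we wish, in which all list colourings of all copies of $K_s^{(k)}$ are canonical. By Ramsey's theorem again, we may assume that the lists in $Z$ either all have size one or all have size at least two. In the first case Theorem~\ref{thm:ER} gives a copy of $H$ that is not $L$-colourable. So all these lists have size at least two.

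The rainbow pattern belongs to $\cP$, so two distinct edges in $Z$ have a common colour in their lists. Take a copy of $K_s^{(k)}$ in $Z$ containing both, and fix this colour on them. Allow each other edge two colours from its list. This gives $2^{\binom sk-2}$ colourings, all canonical and none rainbow.

There are at most $2^ks!$ canonical patterns. Each one that is not rainbow has at most $s^{k-1}$ classes, and each class has at most two possible colours. Hence $2^{\binom sk-2}\le2^ks!\,2^{s^{k-1}}$, which is false when $s$ is large in terms of $k$.

For $k=2$ and $s=4$ we argue directly. Take one of the sixteen colourings. If it is monochromatic, changing one edge makes it non-canonical. So it is lexicographic, with classes $\{12,13,14\}$, $\{23,24\}$ and $\{34\}$, say. Any change to $13$ alone, or to $14$ alone, makes it non-canonical. Hence these are the two fixed edges. A change to $23$ alone keeps it canonical only if the new colour is that of $34$, and the same holds for $24$. Changing both then leaves exactly two colours, which is not canonical.
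\end{proof}

\begin{definition}[Thick hypergraphs]
We call $H$ \emph{thick} if $t>2k$ and the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item Every $J\subseteq H$ with $2k<v(J)\le4k$ has $w(J)>2w_0$.
\item For every set $U$ of at most $2k$ vertices, $H-U$ contains a family of edge-disjoint copies of $K_s^{(k)}$ with the following property. If a copy $H'$ of $H$, on any vertex set, shares more than $2k$ vertices with $H$ and $w(H\cap H')\le2w_0$, then $H'$ contains a member of the family.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:thick}
If $H$ is thick, then every canonical family on $H$ is unobstructed.
\end{lemma}

\begin{proof}
Let $F$ be sparse. Choose a maximal family $\cQ$ of copies of $H$ in $F$, any two of which share at most $2k$ vertices. Split $\cQ$ into components under the relation of sharing an edge. List one component as $Q_1,Q_2,\dots$ so that each copy after the first shares an edge with an earlier one, and put $F_i=Q_1\cup\dots\cup Q_i$. By~\eqref{eq:bal} and induction,
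\[
w(F_i)=w(F_{i-1})+w_0-w(Q_i\cap F_{i-1})\le w(F_{i-1})\le w_0 .
\]
For $j>i$, sparseness gives $w(F_i\cup Q_j)\ge0$, and hence $w(Q_j\cap F_i)\le2w_0$. By (T1), the number $v(Q_j\cap F_i)$ never lies in $(2k,4k]$. It is at most $2k$ for $i=1$ and grows by at most $2k$ at each step. So it is at most $2k$ for all $i<j$.

Let $U_1=\emptyset$ and $U_j=V(Q_j)\cap V(F_{j-1})$ for $j\ge2$. The $k$-graphs $Q_j-U_j$, taken over all components, are pairwise edge-disjoint. Apply (T2) to each of them. Every copy $H'$ of $H$ in $F$ shares more than $2k$ vertices with some $Q\in\cQ$, and $w(Q\cap H')\le2w_0$ because $Q\cup H'$ is sparse. We thus obtain edge-disjoint copies of $K_s^{(k)}$ in $F$ such that every copy of $H$ in $F$ contains one of them.

Take $\ell$ from Lemma~\ref{lem:small} with $r=v(F)$, and suppose that every copy of $H$ in $K_\ell^{(k)}$ is $L$-colourable. Place $F$ on the $r$ vertices given by that lemma. Colour the chosen cliques non-canonically from their lists, and give the other edges any colours from their lists. No copy of $H$ is then canonical.
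\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:unob}]
In both cases $m>1$ will be clear. A thick $k$-graph contains $K_s^{(k)}$, and $s\ge k+2$. So by Lemma~\ref{lem:thick} it suffices to check that $H$ is strictly balanced and thick. We compute weights with $m=(h-1)/(t-k)$. Strict balance follows once every $J\subseteq H$ with $k<v(J)<t$ has $w(J)>w_0$. We also show that
\begin{equation}\label{eq:gap}
w(J)>2w_0\quad\text{for all }J\subseteq H\text{ with }2k<v(J)\le t-3,
\end{equation}
which gives (T1) as $t\ge4k+3$.

\emph{Cliques.} The least weight on $j$ vertices is $\omega(j)=j-\binom jk/m$. This function is strictly concave on the integers $j\ge k$, and $\omega(k)=\omega(t)=w_0$. This gives strict balance. It also shows that~\eqref{eq:gap} needs checking only at $j=2k+1$ and $j=t-3$.

As $t\to\infty$, these two values of $\omega$ tend to $2k+1$ and $4k-3$, and both limits exceed $2k>2w_0$. For $k=2$ both values equal $5(t-3)/(t+1)$, while $2w_0=4t/(t+1)$, so $t\ge16$ suffices.

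By~\eqref{eq:gap}, the clique $H'$ in (T2) misses at most two vertices of $H$. Hence three vertex-disjoint copies of $K_s^{(k)}$ in $H-U$ form a suitable family. They exist when $t\ge2k+3s$, which for $k=2$ is again $t\ge16$.

\emph{Almost every graph.} By standard concentration estimates, almost every graph on $t$ vertices has the following properties. All degrees are $(1/2+o(1))t$, any $j$ vertices span at most $j^2/4+o(t^2)$ edges, and there are $\Omega(t^4)$ copies of $K_4$. Then $m=(1/4+o(1))t$ and $w_0=2-o(1)$. Let $J\subseteq H$ have $j$ vertices.
\begin{itemize}
\item If $j\le t/20$, then $w(J)\ge j-j^2/(2m)\ge0.89j$.
\item If $t/20\le j\le0.99t$, then $w(J)\ge j(1-j/t)-o(t)=\Omega(t)$.
\item If $j=t-i$ with $i\le t/100$, then $J$ misses at least $(0.49-o(1))ti$ edges, so $w(J)\ge w_0+0.95i$.
\end{itemize}
These bounds give strict balance and~\eqref{eq:gap}.

For $H'$ as in (T2), the graph $H\cap H'$ has at least $t-2$ vertices and weight less than $4$. So it has at least $m(t-6)=h-O(t)$ edges. On the other hand, $H-U$ contains $\Omega(t^4)$ copies of $K_4$, and each edge lies in at most $t^2$ of them. Hence $H-U$ contains $\Omega(t^2)$ edge-disjoint copies of $K_4$, and $H'$ contains one of these.
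\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:order}}\label{app}

We use the container theorem of Balogh, Morris and Samotij~\cite[Theorem~2.2]{BMS} and Saxton and Thomason~\cite{ST}. Here $\Delta_j(\cH)$ is the largest number of edges of $\cH$ containing a given set of $j$ vertices.

\begin{theorem}\label{thm:containers}
For all $h\in\NN$ and $D,\eps>0$ there is $D'$ such that the following holds. Let $0<\tau<1$, and let $\cH$ be a non-empty $h$-graph with $\Delta_j(\cH)\le D\tau^{j-1}e(\cH)/v(\cH)$ for all $j\in[h]$. Then there is a map $\Gamma$ such that every independent set $Y$ satisfies $S\subseteq Y\subseteq S\cup\Gamma(S)$ for some $S$ with $|S|\le D'\tau v(\cH)$, where $\Gamma(S)$ spans fewer than $\eps e(\cH)$ edges.
\end{theorem}

An \emph{$r$-palette} assigns a set $\Pi(T)$ of at most $r$ colours to each $T\subseteq[n]$ with $0\le|T|<k$. A colouring \emph{obeys} $\Pi$ if each edge $e$ has either a colour from $\bigcup_{T\subsetneq e}\Pi(T)$ or a private colour $\star_e$. The first lemma follows the method of~\cite{AKMMlist,NS}.

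\begin{lemma}\label{lem:palette}
There is $\xi>0$ such that for every $r$ there is $C$ for which the following holds a.a.s. No $k$-graph obtained from $\bG(n,C\tau)$ by deleting at most $\xi CN$ edges has a $\cP$-free colouring that obeys an $r$-palette.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:ER} and averaging over vertex sets of a fixed large size, there is $\xi>0$ with the following property. Any colouring of all but at most $3\xi n^k$ of the $k$-subsets of $[n]$ contains at least $\xi n^t$ copies of $H$ with a pattern in $\cP$.

Fix an $r$-palette. Let the vertices of $\cH$ be the pairs $(e,c)$ such that the palette permits the colour $c$ on the $k$-set $e$. Let its edges be the coloured copies of $H$ with a pattern in $\cP$. Then $v(\cH)=\Theta(n^k)$ and $e(\cH)=\Theta(n^t)$. By~\eqref{eq:bal}, $\Delta_j(\cH)=O(\tau^{j-1}n^{t-k})$. All these constants depend only on $r$ and $H$.

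Theorem~\ref{thm:containers} gives sets $S$ of size $O(N)$ such that each $\Gamma(S)$ spans fewer than $\xi n^t$ edges. So for each $S$, at least $2\xi n^k$ of the $k$-sets do not occur in $S\cup\Gamma(S)$.

Suppose that a colouring as in the statement obeys our palette. It is an independent set in $\cH$. Hence, for some $S$, the random $k$-graph contains the $|S|$ distinct $k$-sets occurring in $S$, and at most $\xi CN$ of those not occurring in $S\cup\Gamma(S)$. These two events are independent. By Chernoff's inequality the total probability is at most
\[
\sum_{j\le O(N)}\binom{v(\cH)}j(C\tau)^je^{-\xi CN/4}\le e^{O(N\log C)-\xi CN/4}\le e^{-N}
\]
for large $C$. Up to renaming colours there are $\exp(O(n^{k-1}\log n))$ palettes. This is $e^{o(N)}$ because $m>1$, and a union bound completes the proof.
\end{proof}

Given a colouring of $\bG(n,p)$, call a colour \emph{$\gamma$-heavy at $T$} if at least $\gamma pn^{k-|T|}$ edges of that colour contain $T$. An edge $e$ is \emph{$\gamma$-heavy} if its colour is $\gamma$-heavy at some $T\subsetneq e$, and \emph{$\gamma$-light} otherwise. A copy of $H$ is a \emph{$\gamma$-clash} if one of its $\gamma$-light edges has the same colour as another of its edges. Let $Z_\gamma$ be the maximum number of $\gamma$-clashes over all colourings. Decreasing $\gamma$ cannot increase $Z_\gamma$.

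\begin{lemma}\label{lem:clash}
For every $\rho>0$ there is $\gamma>0$ such that, for every sufficiently large constant $C$ and all large $n$, we have $\EE Z_\gamma\le\rho C^hN$ in $\bG\sim\bG(n,C\tau)$.
\end{lemma}

\begin{proof}
In this proof, constants in $O(\cdot)$ depend only on $H$. Put $p=C\tau$ and $M=\lceil1/\gamma\rceil$. Let $a_2$ be a large constant, let $a_1=a_2^{5/2-h}$, and suppose that $C\ge a_1+a_2$. Place each edge of $\bG$ independently in $\bG_1$ with probability $a_1/C$, in $\bG_2$ with probability $a_2/C$, and otherwise in neither. Given $\bG_1$, the remaining $k$-sets lie in $\bG_2$ independently, each with probability at most $2a_2\tau$.

Consider labellings $\psi\colon E(\bG_1)\to[M]\times\{\text{light},\text{heavy}\}$. Let $\cQ(\psi)$ be the family of copies of $H$ on $[n]$ with exactly two edges in $\bG_1$, where these two edges have the same number and at least one is labelled light. Call such a copy \emph{present} if its other edges lie in $\bG_2$. Let $\nu(\psi)$ be the largest number of present members of $\cQ(\psi)$ no two of which share an edge of $\bG_2$. Put $\lambda(\psi)=|\cQ(\psi)|(2a_2\tau)^{h-2}$.

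Counting all families of present copies that are disjoint in $\bG_2$ gives $\EE[2^{\nu(\psi)}\mid\bG_1]\le e^{\lambda(\psi)}$. Summing over $\psi$ and applying Jensen's inequality, we get
\begin{equation}\label{eq:max}
\EE\max_\psi\big(\nu(\psi)\log2-\lambda(\psi)\big)\le\EE[e(\bG_1)]\log(2M)\le a_1N\log(2M).
\end{equation}

Now take a colouring of $\bG$ attaining $Z_\gamma$, chosen as a function of $\bG$ alone. Map its colours to $[M]$ uniformly and independently. Let $\psi$ record, for each edge of $\bG_1$, the image of its colour and whether it is $\gamma$-light.

Fix $0\le i<k$. A light edge shares its colour with $O(\gamma pn^{k-i})$ edges that meet it in $i$ vertices. Two different colours have the same image with probability at most $\gamma$. So the expected number of pairs in $\bG_1$ that meet in $i$ vertices, have the same number and include a light edge is $O(\gamma a_1^2\tau^2n^{2k-i})$. Each such pair lies in $O(n^{t-2k+i})$ copies of $H$. Therefore
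\[
\EE\lambda(\psi)=O(\gamma a_1^2a_2^{h-2}N).
\]

The expected number of present members of $\cQ(\psi)$ is at least $a_1^2a_2^{h-2}C^{-h}\,\EE Z_\gamma$. Their number exceeds $\nu(\psi)$ by at most the number of pairs of them that share an edge of $\bG_2$. By~\eqref{eq:bal}, even ignoring the labels, the expected number of such pairs is $O(a_1^4a_2^{2h-5}N)+o(N)$. Combining these bounds with~\eqref{eq:max} and dividing by $a_1^2a_2^{h-2}N$ gives
\[
\frac{\EE Z_\gamma}{C^hN}=O\big(\gamma+a_2^{-1/2}\log(2M)+a_2^{2-h}\big)+o(1).
\]
Since $h\ge3$, this is at most $\rho$ if we first choose $\gamma$ small and then $a_2$ large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Take $\xi$ from Lemma~\ref{lem:palette}, and put $z=\lceil8/\xi\rceil$ and $\gamma_0=1$. For $j=0,\dots,z-1$ in turn, let $C_j$ be given by Lemma~\ref{lem:palette} for $r=\lceil2/\gamma_j\rceil$, and let $\gamma_{j+1}\le\gamma_j$ be given by Lemma~\ref{lem:clash} for $\rho_j=\xi C_j^{1-h}/(40z)$. Let $C$ be large in terms of all these constants, and put $p=C\tau$. For a $k$-graph $G$, let $\bG_j$ keep each edge of $G$ independently with probability $C_j/C$.

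With probability at least $9/10-o(1)$, the outcome $G$ of $\bG(n,p)$ has the following properties.
\begin{enumerate}[(i)]
\item Every $T$ with $|T|<k$ lies in at most $2pn^{k-|T|}$ edges.
\item $Z_{\gamma_{j+1}}\le10z\rho_jC^hN$ for every $j<z$.
\item For every $j<z$, the conclusion of Lemma~\ref{lem:palette} holds for $\bG_j$ with probability at least $9/10$.
\end{enumerate}
Here (i) follows from Chernoff's inequality, as $pn\ge n^\eta$, and (ii) and (iii) follow from Markov's inequality. We show that every such $G$ satisfies $G\to\cP$, which gives $p_c\le C\tau$.

Suppose that $G$ has a $\cP$-free colouring. For some $j<z$, at most $2CN/z$ edges are both $\gamma_j$-light and $\gamma_{j+1}$-heavy. Delete these edges from $\bG_j$, and also delete one edge from each $\gamma_{j+1}$-clash contained in $\bG_j$. The expected number of deleted edges is at most
\[
2C_jN/z+10z\rho_jC_j^hN\le\xi C_jN/2 .
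\]
So for some outcome of $\bG_j$, at most $\xi C_jN$ edges are deleted and the conclusion of Lemma~\ref{lem:palette} holds.

Each remaining edge is $\gamma_j$-heavy or $\gamma_{j+1}$-light. Give each edge $e$ of the second kind the colour $\star_e$. This changes the pattern of no remaining copy of $H$, since no clash remains. By (i), at most $2/\gamma_j$ colours are $\gamma_j$-heavy at any set $T$. We have therefore obtained a $\cP$-free colouring that obeys a $\lceil2/\gamma_j\rceil$-palette, contradicting Lemma~\ref{lem:palette}.
\end{proof}

\end{document}
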